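\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tI}{\mathrm{I}}
\newcommand{\tII}{\mathrm{II}}
\newcommand{\tIII}{\mathrm{III}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Surface subgroups]{Surface subgroups of nonarchimedean simple groups of rank at least three}
\author{Claude}
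\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every almost simple algebraic group of relative rank at least three, over any nonarchimedean local field, contains the fundamental group of a closed hyperbolic surface as a discrete and undistorted subgroup. For $\SL_4$ we obtain an open set of such representations, including Zariski dense ones. We start from a polygon of maximal isotropic subspaces in a six-dimensional orthogonal or symplectic space. It carries a family of singular operators whose products we control, and these deform to representations of triangle groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a nonarchimedean local field, of any characteristic, and $G\subset \SL_N$ a connected semisimple group over $k$. We use the sup norm on vectors and matrices. A {\em surface group} is the fundamental group of a closed orientable surface of genus at least two. A homomorphism $\rho:\Gamma \ra G(k)$ from a finitely generated group is {\em undistorted} if there are constants $a,a'>0$ with
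\begin{equation}\label{eqn:undistorted}
\log\|\rho(\gamma)\|\ge a|\gamma|-a', \quad \gamma\in\Gamma,
\end{equation}
where $|\gamma|$ is the word length. Equivalently, the orbit maps to the Bruhat--Tits building are quasi-isometric embeddings. If $\Gamma$ is torsion-free then such a $\rho$ is injective with discrete image, and $\Gamma$ acts freely on the building.

We ask which groups $G(k)$ contain discrete surface subgroups. In rank one there are none, as the building is a tree \cite{Iha,Ser}. Work in higher rank includes:
\begin{enumerate}
\item the questions of Fisher, Larsen, Spatzier, and Stover \cite{FLSS} on free actions of surface groups on products of locally finite trees, and on their representations in positive characteristic;
\item undistorted copies of $\bZ^2*\bZ$ in lattices of $\SL_3(k)$, due to Douba, Kubrak, and Tsouvalas \cite{DKT}, and discrete realizations of general free products \cite{Tso};
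\item undistorted surface groups over valued fields that are not locally compact, in $\SL_n(\bR(X))$ \cite{BIPP} and in $\SL_5(k(t))\times\SL_5(k(t))$ \cite{Tso}.
\end{enumerate}
Tsouvalas \cite[\S 1]{Tso} records as open whether any $G(k)$ has a discrete hyperbolic subgroup that is not virtually free.

We settle the question for all almost simple groups whose rank is not two. Every almost $k$-simple group of $k$-rank at least three contains an undistorted surface group (Theorem~\ref{theo:main}). For $\SL_4(k)$, whose building has dimension three, we find an open set of undistorted representations of the genus-four surface group, containing Zariski dense ones (Theorem~\ref{theo:SL4}). Our method does not decide the case of rank two.

Over $\bR$, open sets of undistorted representations usually come from the Anosov property. This is unavailable here, since a continuous map from a circle to a flag variety over $k$ is constant. We use instead a finite family of invariant cones, in the tradition of ping-pong \cite{Tits} and of the multicone criteria of \cite{ABY,BPS}. Our cones are not strictly contracted. Their invariance survives perturbation nevertheless, because they are both compact and open.

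The paper is arranged as follows. Section~\ref{sect:words} gives a normal form in two triangle groups. In Section~\ref{sect:polygons} we introduce polygons of isotropic subspaces and the associated singular operators. Section~\ref{sect:cones} contains the main estimate, a lower bound for products of these operators and their perturbations. We deform the operators to representations in $\SL_4$ in Section~\ref{sect:orth}, and in $\Sp_6$ in Section~\ref{sect:symp}. Section~\ref{sect:apps} treats general groups.

\section{Triangle groups and admissible words}
\label{sect:words}

For $n=7$ or $10$, consider the cocompact Fuchsian triangle group
$$T_n=\langle s,r \mid s^2=r^n=(sr)^4=1\rangle.$$
A sequence $(m_1,\ldots,m_\ell)$ is {\em admissible} if
\begin{itemize}
\item each $m_i$ lies in $\{1,\ldots,n-2\}$;
\item no block of consecutive terms has the form $1,2,\ldots,2,1$, where the number of $2$'s may be zero.
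\end{itemize}

\begin{lemm}\label{lemm:normal}
Each $\gamma\in T_n\setminus\langle r\rangle$ can be written
\begin{equation}\label{eqn:word}
\gamma=r^i\,(sr^{-m_\ell})\cdots(sr^{-m_1})\,sr^j
\end{equation}
with $(m_1,\ldots,m_\ell)$ admissible and $\ell\ge 0$.
\end{lemm}

\begin{proof}
Consider the expressions (\ref{eqn:word}) with exponents in $\bZ/n\bZ$ and $\ell$ minimal. No term of the sequence is zero, so we represent the terms in $\{1,\ldots,n-1\}$. Choose an expression for which their sum is least. The relations give
$$srs=r^{-1}(sr^{-1}s)r^{-1}.$$
Thus, without changing $\gamma$ or $\ell$, we may replace a term $n-1$ by $1$ and add one to its neighbors. Conversely, we may replace a term $1$ by $n-1$ and subtract one from its neighbors. At the ends of the sequence the change is absorbed by $r^i$ or $r^j$. By minimality of $\ell$, these moves never produce a zero.

The first move lowers the sum by at least $n-4$, so $n-1$ does not occur. Given a block $1,2,\ldots,2,1$, apply the second move to its first term, then to its second term, and so on. This eventually turns the last term into zero, a contradiction.
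\end{proof}

\section{Polygons of isotropic subspaces}
\label{sect:polygons}

\subsection*{The set-up}
We work with a six-dimensional $k$-vector space $W$ carrying a nondegenerate bilinear form, symmetric for $n=10$ and alternating for $n=7$. Put $\varepsilon=1$ and $\varepsilon=-1$ in the respective cases. We require an isometry $R$ with $R^n=\varepsilon$, and vectors $v_j=R^jv_0$ satisfying
\begin{equation}\label{eqn:gram}
\pr{v_0}{v_j}=\begin{cases}0 & \text{ if } j=0,1,2,n-2,n-1,\\
1 & \text{ if } 3\le j\le n-3.\end{cases}
\end{equation}
The form vanishes on $P_j=\mathrm{span}(v_{j-1},v_j,v_{j+1})$, and the matrix pairing $P_0$ with $P_3$ is unitriangular. Hence
$$\dim P_j=3,\quad P_j^{\perp}=P_j,\quad W=P_j\oplus P_{j+3}.$$

\subsection*{The orthogonal case}
Let $V$ be the four-dimensional space generated by $e_j$, $j\in\bZ/5\bZ$, subject to $\sum e_j=0$. Define $C\in\SL(V)$ by $Ce_j=e_{j+1}$. Take $W=\bigwedge^2V$ with the wedge pairing, normalized by $e_0\wedge e_1\wedge e_2\wedge e_3=1$, and set
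$$v_{2j}=e_j\wedge(e_{j+1}+e_{j+3}),\quad v_{2j+1}=e_j\wedge e_{j+1}.$$
Then $v_0$ pairs to zero with $v_{-1},v_0,v_1,v_2$ and to one with $v_3,v_4,v_5,v_7$. Likewise $v_1$ pairs to zero with $v_1,v_3$ and to one with $v_5$. By symmetry and $C$-invariance, $\pr{v_i}{v_j}$ depends only on $j-i$ and is given by (\ref{eqn:gram}). In particular the $v_j$ span $W$, and $v_j\mapsto v_{j+1}$ defines an isometry $R$. We have
\begin{equation}\label{eqn:rulings}
R^2=\textstyle\bigwedge^2C,\quad P_0=e_0\wedge V,\quad P_1=\bigwedge^2\Pi,\quad \text{where } \Pi=\mathrm{span}(e_0,e_1,e_3).
\end{equation}
Geometrically, the $P_j$ alternate between the two families of planes on the Klein quadric.

\subsection*{The symplectic case}
Give $k^7$, with basis $v_0,\ldots,v_6$, the alternating form such that for $i<j$ we have $\pr{v_i}{v_j}=1$ if $j-i\in\{3,4\}$, and $\pr{v_i}{v_j}=0$ otherwise. This form has rank six. It is preserved by the shift $v_j\mapsto v_{j+1}$, where $v_7=-v_0$. Let $W$ be the quotient by the radical and $R$ the induced isometry. The characteristic polynomial of $R$ divides $x^7+1$.

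\subsection*{An operator of square zero}
Fix $b\in k$ such that
\begin{equation}\label{eqn:b}
|b|=1,\quad (1+b)(1+b^2)(1+b+b^2)\neq 0.
\end{equation}
For $\delta\in k$ with $0<|\delta|<1$, the symmetric matrix
$$S=\left(\begin{matrix}\delta^{-1}&1&0\\ 1&-b&b\\ 0&b&b\delta\end{matrix}\right)$$
has determinant $-b(b\delta^{-1}+b+\delta)\neq0$. Identify $y_1v_{-1}+y_2v_0+y_3v_1\in P_0$ with the vector $y=(y_1,y_2,y_3)$, and define $L:W\ra P_0\subset W$ by
$$Lw=S\cdot\big(\pr{w}{v_{-1}},\pr{w}{v_0},\pr{w}{v_1}\big).$$
Its kernel and image both equal $P_0$. Its adjoint with respect to the form is $L^\dagger=\varepsilon L$. We put
$$L_m=LR^{-m}.$$
These operators will be the leading terms of the letters $sr^{-m}$ in (\ref{eqn:word}).

For $y\in P_0$ write $\lambda_m(y)=\pr{y}{v_m}$. Equation~(\ref{eqn:gram}) gives $\lambda_0=\lambda_1=\lambda_{n-1}=0$ and
\begin{equation}\label{eqn:lambda}
\begin{array}{c}
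\lambda_2=y_1,\quad \lambda_3=y_1+y_2,\quad \lambda_{n-3}=y_2+y_3,\quad \lambda_{n-2}=y_3,\\[2pt]
\lambda_m=y_1+y_2+y_3 \quad\text{for } 4\le m\le n-4.
\end{array}
\end{equation}
Setting $\Lambda_m=(\lambda_{m-1},\lambda_m,\lambda_{m+1})$, we have $L_m|P_0=S\Lambda_m$. For example,
\begin{equation}\label{eqn:L12}
L_1y=by_1(0,1,\delta),\quad L_2y=\big(y_1,\ by_2,\ by_1+b\delta(y_1+y_2)\big).
\end{equation}
Let $u=v_0+\delta v_1$. For any $w\in W$ the first coordinate of $L_1w$ is $\delta^{-1}\pr{w}{u}$, so
\begin{equation}\label{eqn:square}
L_1^2w=b\delta^{-1}\pr{w}{u}\,u.
\end{equation}
This is the limiting form of the relation $(sr^{-1})^4=1$.

\section{Invariant cones}
\label{sect:cones}

Let $f:E\ra E'$ be linear, $K\subset\bP(E)$, and $U\subset\bP(E')$. We write $f(K)\subset U$ if no line in $K$ is killed by $f$ and the images of these lines lie in $U$. We shall use the following consequence of compactness twice.

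\begin{lemm}\label{lemm:open}
Suppose that $K$ is compact, $U$ is open, and $f(K)\subset U$. Then there is a $c>0$ such that every $f'$ sufficiently close to $f$ satisfies $f'(K)\subset U$ and $\|f'w\|\ge c\|w\|$ for $[w]\in K$. \qed
\end{lemm}

\begin{prop}\label{prop:key}
For each sufficiently small $\delta\neq 0$, there exist $c>0$ and open neighborhoods $\cN_m\subset\End(W)$ of $L_m$ such that
$$\|M_\ell\cdots M_1\|\ge c^\ell$$
whenever $(m_1,\ldots,m_\ell)$ is admissible and $M_i\in\cN_{m_i}$.
\end{prop}

\begin{proof}
We assign a type $\tI$, $\tII$, or $\tIII$ to each admissible sequence. The empty sequence has type $\tIII$. Appending $m$ to a sequence of type $X$ gives the type $X'$ listed in the table below. A sequence has type $\tI$ exactly when it ends in a $1$ followed by some number of $2$'s. Thus the one missing case, $X=\tI$ and $m=1$, never arises.

\smallskip\noindent{\em The limit $\delta\ra0$.}
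Each type has its own coordinates $z=(z_1,z_2,z_3)$ on $P_0$, defined by $y=\Phi_Xz$, where
$$\Phi_{\tI}=\mathrm{diag}(\delta,1,1),\quad \Phi_{\tII}=\mathrm{Id},\quad \Phi_{\tIII}=S.$$
The last column of the table is the limit of $\Phi_{X'}^{-1}L_m\Phi_X$ as $\delta\ra0$. In the starred rows we first multiply by $\delta$.
$$
\begin{array}{|c|c|c|l|}
\hline
X & m & X' & \text{limiting image of } z\\
\hline
\tI & 2 & \tI & (z_1,\ bz_2,\ 0)\\
\tI & 3 & \tII & (z_1+z_2,\ bz_3,\ bz_2)\\
\tI & 4,\ldots,n-2 & \tIII & \Lambda_m(0,z_2,z_3)\\
\hline
\tII & 1 & \tI & (0,\ bz_1,\ 0)\\
\tII & 2 & \tII & (z_1,\ bz_2,\ bz_1)\\
\tII & 3,\ldots,n-2 & \tIII & \Lambda_m(z_1,z_2,z_3)\\
\hline
\tIII & 1 & \tI & (0,\ bz_1,\ 0)\quad *\\
\tIII & 2 & \tII & (z_1,\ 0,\ bz_1)\quad *\\
\tIII & 3,\ldots,n-3 & \tIII & \Lambda_m(z_1,0,0)\quad *\\
\tIII & n-2 & \tIII & (z_1+bz_3,\ bz_2,\ 0)\\
\hline
\end{array}
$$
The entries follow from (\ref{eqn:lambda}) and (\ref{eqn:L12}), using $\delta Sz\ra(z_1,0,0)$ in the starred rows. For the second row, apply $S$ to
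$$\Lambda_3(\delta z_1,z_2,z_3)=\big(\delta z_1,\ \delta z_1+z_2,\ z_2+z_3+O(\delta)\big).$$
For the last row, the exact value is
$$\Lambda_{n-2}(Sz)=\big(z_1+b(1+\delta)z_3,\ bz_2+b\delta z_3,\ 0\big).$$

\smallskip\noindent{\em Cones for the limiting maps.}
For $0<\eta,\theta<1$, consider the compact open subsets of $\bP^2(k)$
$$\begin{array}{rcl}
U_{\tI}&=&\{|z_1|\le\eta|z_2|,\ |z_3|\le\eta|z_2|\},\\
U_{\tII}&=&\{|z_2|\le\eta|z_1|,\ |z_3-bz_1|\le\eta|z_1|\},\\
U_{\tIII}&=&\{|z_1|\ge\theta\|z\|,\ |z_1+bz_3|\ge\theta\|z\|\}.
\end{array}$$
We claim that, for suitable $\eta$ and $\theta$, each limiting map sends $U_X$ into $U_{X'}$.

For the rows with $X'=\tI$ or $\tII$ this is immediate from $|b|=1$ and the ultrametric inequality. In the last row, the image $z'$ of $z\in U_{\tIII}$ satisfies
$$|z'_1|=|z'_1+bz'_3|=|z_1+bz_3|\ge\theta\|z\|\ge\theta\|z'\|.$$

Three rows remain. As $\theta\ra0$, the sets $U_{\tIII}$ exhaust
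$$\Omega=\{z_1(z_1+bz_3)\neq0\}.$$
The vectors $\Lambda_m(1,0,0)$ for $3\le m\le n-3$, and $\Lambda_m(0,1,0)$ for $4\le m\le n-2$, are among
$$(1,1,1),\quad(1,1,0),\quad(1,0,0).$$
The vectors $\Lambda_m(1,0,b)$ for $3\le m\le n-2$ are the consecutive triples in
$$\begin{array}{ll}
(1,\,1,\,b,\,b,\,0) & \text{ if } n=7,\\
(1,\,1,\,1+b,\,1+b,\,1+b,\,b,\,b,\,0) & \text{ if } n=10.
\end{array}$$
All of these lie in $\Omega$ by (\ref{eqn:b}). As $\eta\ra0$, the sets $U_{\tI}$ and $U_{\tII}$ shrink to $[0,1,0]$ and $[1,0,b]$. So for small $\eta$ the images in the three remaining rows form a compact subset of $\Omega$, independent of $\theta$. Taking $\theta$ small proves the claim.

\smallskip\noindent{\em Perturbation.}
By Lemma~\ref{lemm:open}, for small $\delta\neq0$ the compact open subsets $K_X=\Phi_X(U_X)$ of $\bP(P_0)$ satisfy $L_m(K_X)\subset K_{X'}$ for every row. Fix such a $\delta$. For $\nu>0$, thicken $K_X$ to the compact open subset of $\bP(W)$
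$$\tilde K_X=\{[y+w]:[y]\in K_X,\ w\in P_3,\ \|w\|\le\nu\|y\|\}.$$
Since $L_m$ has image $P_0$, the points of $\bP(W)$ that it sends into $K_{X'}$ form an open set. This set contains $K_X$, hence contains $\tilde K_X$ when $\nu$ is small. Therefore $L_m(\tilde K_X)\subset\tilde K_{X'}$.

A second application of Lemma~\ref{lemm:open} gives $\cN_m$ and $c$ such that each $M\in\cN_m$ sends $\tilde K_X$ into $\tilde K_{X'}$, with $\|Mw\|\ge c\|w\|$ there. Now apply $M_1,\ldots,M_\ell$ in turn to a vector representing a point of $\tilde K_{\tIII}$.
\end{proof}

\begin{coro}\label{coro:criterion}
Retain the notation of Proposition~\ref{prop:key}. Let $\sigma:T_n\ra\GL(W)$ be a map of sets such that
\begin{itemize}
\item for each $h\in T_n$, the set $D_h=\{\sigma(hd)\sigma(d)^{-1}:d\in T_n\}$ is finite;
\item for $h=sr^{-m}$ with $1\le m\le n-2$, each element of $D_h$ has the form $\mu M$, with $M\in\cN_m$ and $|\mu|\ge2/c$.
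\end{itemize}
Then $\sigma$ satisfies an inequality of the form (\ref{eqn:undistorted}).
\end{coro}

\begin{proof}
Write $\gamma$ as in Lemma~\ref{lemm:normal}. Up to invertible factors on the left and right drawn from a finite set, $\sigma(\gamma)$ is a product of $\ell$ matrices $\mu_iM_i$ with $M_i\in\cN_{m_i}$. That product has norm at least $2^\ell$, while $|\gamma|\le n(\ell+2)$.
\end{proof}

\section{Deformation in the orthogonal case}
\label{sect:orth}

Take $n=10$ and fix $\delta$ as in Proposition~\ref{prop:key}.

\subsection*{Two nilpotent matrices}
By (\ref{eqn:rulings}), the operator $RL$ induces an isomorphism
$$\textstyle\bigwedge^2(V/ke_0)=W/P_0\ra P_1=\bigwedge^2\Pi.$$
For three-dimensional spaces, every isomorphism of exterior squares is a scalar multiple of the exterior square of an isomorphism. Hence there are $B_0\in\End(V)$ and $\kappa\in k^\times$ with
$$\ker B_0=ke_0,\quad B_0V=\Pi,\quad \textstyle\bigwedge^2B_0=\kappa RL.$$
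Set $A_0=B_0C^{-1}$, so that $\bigwedge^2A_0=\kappa RL_1R^{-1}$.

We claim that $B_0$ and $A_0$ are nilpotent. Since $RL=L_1^\dagger$, Equation~(\ref{eqn:square}) shows that $\bigwedge^2(B_0^2)$ is a non-zero multiple of $w\mapsto\pr{w}{u}u$. Thus $B_0^2$ has rank two, and its kernel and image both have Pl\"ucker vector $u$. It follows that $B_0^4=0$. The same argument applies to $A_0$, with $Ru$ in place of $u$. Both matrices have rank three, so both have minimal polynomial $x^4$.

\begin{lemm}\label{lemm:deform}
For small $t\in k$ there exist $B_t\in\End(V)$, tending to $B_0$ as $t\ra0$, such that $B_t$ and $B_tC^{-1}$ both have characteristic polynomial $x^4+t$.
\end{lemm}

\begin{proof}
Consider the map $\End(V)\ra k^7$ recording the four non-leading coefficients of the characteristic polynomial of $B$, and the first three for $BC^{-1}$. The fourth coefficients agree because $\det C=1$. By the implicit function theorem, it suffices to show that this map is a submersion at $B_0$.

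By the adjugate formula, the differential at $B$ of the $i$th coefficient is $H\mapsto-\tr(q_i(B)H)$, with $q_i$ monic of degree $i-1$. A linear relation among our seven differentials thus amounts to an equation
$$f(B_0)=C^{-1}g(A_0),\quad \deg f\le3,\ \deg g\le2.$$
Put $Y=B_0f(B_0)=A_0g(A_0)$. Then
$$Y=f(B_0)B_0=C^{-1}g(A_0)A_0C=C^{-1}YC.$$
Since $Y$ kills $e_0$ and commutes with $C$, it vanishes. The minimal polynomials have degree four, so $g=0$ and then $f=0$.
\end{proof}

\subsection*{The representation}
For small $\tau\in k^\times$, set $B=\tau^{-1}B_{\tau^4}$. Then
$$B,C\in\SL(V),\quad B^4=(BC^{-1})^4=-1,\quad C^5=1.$$
Let $T^+\subset T_{10}$ be the subgroup of words of even length in $s$ and $r$. With $\beta=rs$ and $\zeta=r^2$, it is the triangle group
$$T^+=\langle\beta,\zeta\mid\beta^4=(\beta\zeta^{-1})^4=\zeta^5=1\rangle.$$
So $\beta\mapsto B$, $\zeta\mapsto C$ defines a homomorphism $T^+\ra\SL(V)/\{\pm1\}$.

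Map $T^+$ onto the affine group of $\bF_5$, sending $\beta$ to $x\mapsto 2x$ and $\zeta$ to $x\mapsto x+1$. The images of $\beta$, $\beta\zeta^{-1}$, $\zeta$ have orders $4,4,5$. Hence the kernel $\Gamma$ is torsion-free of index $20$. Its Euler characteristic is $20(\frac14+\frac14+\frac15-1)=-6$, so it is a surface group of genus four.

The restriction to $\Gamma$ lifts to $\SL(V)$. Indeed, the group
$$\langle\beta,\zeta,\omega\mid\omega\text{ central},\ \omega^2=\zeta^5=1,\ \beta^4=(\beta\zeta^{-1})^4=\omega\rangle$$
maps to $\SL(V)$, with $\omega\mapsto-1$. It also maps to $\bZ/8\bZ$, by $(\beta,\zeta,\omega)\mapsto(1,0,4)$. The kernel of the second map projects isomorphically onto a subgroup of $T^+$ containing $\Gamma$. Write $\rho:\Gamma\ra\SL(V)$ for the resulting lift.

\begin{theo}\label{theo:SL4}
Let $\Gamma$ be the surface group of genus four and $k$ any nonarchimedean local field. For $\tau$ sufficiently small,
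\begin{itemize}
\item every representation in a neighborhood of $\rho$ in $\mathrm{Hom}(\Gamma,\SL_4(k))$ is undistorted;
\item the image of $\rho$ is Zariski dense in $\SL_4$.
\end{itemize}
\end{theo}

\begin{proof}
Taking exterior squares gives a homomorphism $\sigma:T^+\ra\GL(W)$ with $\sigma(r^2)=R^2$. Extend it to a map on $T_{10}$ by setting $\sigma(d)=R^{-1}\sigma(rd)$ for $d\notin T^+$. Let $X=R^{-1}\bigwedge^2B$. For all $d\in T_{10}$ and $\gamma\in T^+$ we have
$$\sigma(d\gamma)=\sigma(d)\sigma(\gamma),\quad \sigma(rd)=R\sigma(d),\quad \sigma(sd)=X^{\pm1}\sigma(d),$$
where the sign is positive exactly when $d\in T^+$.

As $\tau\ra0$ we have $\tau^2X\ra\kappa L$. Since $X$ is an isometry, we also have
$$\tau^2X^{-1}=\tau^2X^\dagger\ra\kappa L^\dagger=\kappa L.$$
Thus for small $\tau$, and $\mu=\kappa\tau^{-2}$, we get
$$X^{\pm1}R^{-m}\in\mu\,\cN_m,\quad|\mu|\ge2/c.$$

Now let $\rho'$ be close to $\rho$. Choose representatives $d_1=1,d_2,\ldots,d_{40}$ for $T_{10}/\Gamma$ and define
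$$\sigma'(d_i\gamma)=\sigma(d_i)\cdot\textstyle\bigwedge^2\rho'(\gamma),\quad\gamma\in\Gamma.$$
For fixed $h$, the matrix $\sigma'(hd)\sigma'(d)^{-1}$ depends only on the coset $d\Gamma$. It varies continuously with $\rho'$, and equals $\sigma(hd)\sigma(d)^{-1}$ when $\rho'=\rho$. The $\cN_m$ are open, so Corollary~\ref{coro:criterion} applies to $\sigma'$. As $\|\bigwedge^2g\|\le\|g\|^2$, the first assertion follows.

For the second, let $H$ be the Zariski closure of $\langle B,C\rangle$ over $\bar k$. The closure of $\rho(\Gamma)$ contains the identity component $H^\circ$. We make two observations, valid for small $\tau$.
\begin{itemize}
\item The matrix $B_0^3$ has image $ke_0$ and kernel $\Pi$, and $\Pi$ is cut out by the functional $e_2^*-e_4^*$. The $C$-translates of $e_0$ span $V$, and those of this functional span $V^\vee$. So the $C^iB_0^3C^j$ span $\End(V)$. The same then holds for the $C^iB^3C^j$, and $H$ acts irreducibly.
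\item The kernel $ke_2$ of $B_0C^{-2}$ is not contained in its image $\Pi$, so this matrix has three non-zero eigenvalues. Hence $g=BC^{-2}$ has three eigenvalues of absolute value greater than one, and one of absolute value less than one.
\end{itemize}
By Clifford's theorem, $H$ permutes transitively the isotypic components for $H^\circ$; say there are $e\le 4$ of them. Since $C^5=1$, the element $C$ fixes each component, so $g$ permutes them cyclically. Its characteristic polynomial is then a polynomial in $x^e$, which forces $e=1$. Some power of $g$ lies in $H^\circ$ and has a simple eigenvalue. Therefore $H^\circ$ acts irreducibly, and is semisimple.

The only simple groups with a non-trivial irreducible representation of dimension dividing four have type $A_1$, $C_2$, or $A_3$. If $H^\circ\neq\SL_4$ then its factors have type $A_1$ or $C_2$, and its Weyl group contains $-1$. The eigenvalues of each element of $H^\circ$ are then stable under inversion, with multiplicities. This fails for the non-trivial powers of $g$.
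\end{proof}

\begin{rema}
The entries of $\rho$ may be taken in a global field. Choose $b,\delta,\tau$ in a dense global subfield $F\subset k$, so that $B_0$ can be defined over $F$. In Lemma~\ref{lemm:deform}, solve the equations on a seven-dimensional affine subspace through $B_0$, defined over $F$, on which the differential is invertible. The solution is isolated, hence algebraic over $F$. In particular, for each prime $p$, the group $\Gamma$ embeds in $\SL_4$ of a global field of characteristic $p$.
\end{rema}

\section{Deformation in the symplectic case}
\label{sect:symp}

In characteristic two the wedge pairing is alternating, so $\bigwedge^2\rho$ is already an undistorted representation in $\Sp_6(k)$. We therefore assume that the characteristic is not two, and take $n=7$. Put $k'=k(\sqrt2)$. Fix $\delta\in k$ small enough for Proposition~\ref{prop:key} to hold over $k'$.

\subsection*{The element of order four}
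Write $N=L_1$, so that $N^\dagger=-RL$. From $L^2=0$ and (\ref{eqn:square}) we obtain
$$NN^\dagger=N^\dagger N=0,\quad (N^\dagger)^2=-N^2,\quad N^3=0.$$
Choose $w_0$ with $\pr{w_0}{u}\neq0$; then $h=\pr{w_0}{N^2w_0}\neq0$. Replacing $w_0$ by $w_0+aNw_0$ preserves $h$ and adds $ah$ to $\pr{w_0}{Nw_0}$. So we may assume $\pr{w_0}{Nw_0}=0$. Set
$$w_1=Nw_0,\quad w_2=N^2w_0,\quad w_3=N^\dagger w_0.$$
The only non-zero pairings $\pr{w_i}{w_j}$ with $i<j$ are
$$\pr{w_0}{w_2}=h,\quad\pr{w_1}{w_3}=-h.$$
These four vectors span a nondegenerate subspace stable under $N$ and $N^\dagger$, on which $N$ has rank two. On its orthogonal complement $N$ is nilpotent of rank one, so the complement has a basis $w_4$, $w_5=Nw_4$.

For $t\in k$ define $Y_t\in\End(W)$ by
$$\begin{array}{c}
w_0\mapsto w_1,\quad w_1\mapsto w_2,\quad w_2\mapsto-2t^2w_3,\quad w_3\mapsto2t^2w_0,\\[2pt]
w_4\mapsto w_5,\quad w_5\mapsto2tw_5-2t^2w_4.
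\end{array}$$
On the last two vectors the eigenvalues are $t(1\pm\sqrt{-1})$. We find
\begin{equation}\label{eqn:Y}
Y_0=N,\quad Y_t^\dagger Y_t=2t^2,\quad Y_t^4=-4t^4.
\end{equation}

The kernel of $N$ is $P_1$, so $N$ maps $P_4$ isomorphically onto $P_0$. For small $t$, the spaces $Y_t(P_4)$ form an analytic family of Lagrangians through $P_0$. Choose an analytic family $g_t\in\Sp(W)$ with $g_0=1$ and $g_tY_t(P_4)=P_0$, and replace $Y_t$ by $g_tY_tg_t^{-1}$. This preserves (\ref{eqn:Y}), and now $Y_t$ maps $Q_t=g_tP_4$ isomorphically onto $P_0$.

\subsection*{The elements of orders two and seven}
Let $Z$ range over the operators
$$Zw=\sum_{i,j=-1}^1z_{ij}\pr{w}{v_i}v_j,\quad z_{ij}=z_{ji}.$$
Then $1+Z$ is symplectic and acts trivially on $P_0$ and on $W/P_0$. The Lagrangian $P'=(1+Z)^{-1}P_3$ is complementary to $P_0$. Let $J:P_0\ra P'$ be the inverse of $L|P'$, and define
$$X_{t,Z}=\begin{cases}L&\text{ on }P',\\-2t^2J&\text{ on }P_0.\end{cases}$$
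Then $X_{0,Z}=L$ and $X_{t,Z}^2=-2t^2$. Since $L^\dagger=-L$, the operator $X_{t,Z}$ multiplies the form by $2t^2$. So for $t\neq0$ we have $R_{t,Z}:=Y_t^{-1}X_{t,Z}\in\Sp(W)$. Explicitly,
$$R_{t,Z}=\begin{cases}(Y_t|Q_t)^{-1}L&\text{ on }P',\\-Y_t^\dagger J&\text{ on }P_0.\end{cases}$$
These formulas remain analytic at $t=0$. There they give $R_{0,Z}=R(1+Z)$, using $L=NR$ on $P_3$ and $-N^\dagger=RL$.

The characteristic polynomial of an element of $\Sp_6$ is determined by its first three non-leading coefficients. For $R(1+Z)$, their differentials at $Z=0$ span the same space as the functionals $\tr(R^aZ)$, $a=1,2,3$. Using (\ref{eqn:gram}) and
$$\tr(R^aZ)=\sum z_{ij}\pr{v_{j+a}}{v_i},$$
we see that the matrix of these functionals in the variables $z_{-1,1},z_{0,1},z_{0,0}$ is triangular, with diagonal entries $-1$. The implicit function theorem gives $Z(t)$, tending to zero with $t$, such that $R_t:=R_{t,Z(t)}$ has the same characteristic polynomial as $R$. In particular $R_t^7=-1$.

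For small $t\neq0$, put
$$X=(\sqrt2\,t)^{-1}X_{t,Z(t)}\in\Sp_6(k').$$
Then $XR_t^{-1}=(\sqrt2\,t)^{-1}Y_t$, whence
$$X^2=R_t^7=(XR_t^{-1})^4=-1.$$
Thus $s\mapsto X$, $r\mapsto R_t$ defines a homomorphism $T_7\ra\Sp_6(k')/\{\pm1\}$. As $t\ra0$ we have
$$\sqrt2\,t\cdot XR_t^{-m}\ra L_m.$$
For small $t$, Corollary~\ref{coro:criterion} therefore applies over $k'$ to any set-theoretic lift of this homomorphism.

Words in which $s$ occurs an even number of times form a subgroup of index two, which maps to $\Sp_6(k)/\{\pm1\}$. Take a surface subgroup of finite index in it. The obstruction to lifting to $\Sp_6(k)$ is a class in $H^2$ of the surface with $\bZ/2\bZ$ coefficients, and it vanishes on any connected double cover. We have proved:

\begin{prop}\label{prop:Sp6}
For every nonarchimedean local field $k$, some surface group admits an undistorted representation in $\Sp_6(k)$.
\end{prop}

\section{Applications to simple groups}
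\label{sect:apps}

\begin{theo}\label{theo:main}
Let $G$ be a connected almost $k$-simple group over a nonarchimedean local field $k$.
\begin{itemize}
\item If $G$ has $k$-rank at least three then $G(k)$ contains a discrete and undistorted surface subgroup.
\item If $G$ has $k$-rank at most one then $G(k)$ contains no discrete surface subgroup.
\end{itemize}
In particular, $\SL_d(k)$ contains discrete surface subgroups for all $d\ge4$.
\end{theo}

\begin{proof}
The second assertion is classical. In rank zero $G(k)$ is compact. In rank one, a torsion-free discrete subgroup acts freely on a tree, hence is free \cite{Ser}.

For the first, we use a theorem of Borel and Tits \cite[Th.~7.2]{BT}: a maximal $k$-split torus of $G$ is a maximal torus of a split reductive $k$-subgroup whose roots are the non-multipliable relative roots of $G$. These roots form an irreducible reduced system of rank at least three. Its Dynkin diagram has a subdiagram of type $A_3$, $B_3$, or $C_3$, and the long roots of $B_3$ form a closed subsystem of type $A_3$. So there is a $k$-homomorphism $\varphi:H\ra G$ with finite kernel, where $H=\SL_4$ or $\Sp_6$.

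The morphism $\varphi$ is finite, so the matrix entries on $H$ are integral over the coordinate ring of $G$. This gives constants $c_1,c_2>0$ with
$$\|h\|\le c_1\|\varphi(h)\|^{c_2},\quad h\in H(k).$$
Composition with $\varphi$ thus preserves (\ref{eqn:undistorted}). Apply this to the representations of Theorem~\ref{theo:SL4} and Proposition~\ref{prop:Sp6}.
\end{proof}

\begin{rema}
The operator $L$ is a rescaled limit of isometries that expand a three-dimensional isotropic subspace, so the construction needs rank three. We do not know whether $\SL_3(k)$, $\Sp_4(k)$, or $G_2(k)$ contains a discrete surface subgroup. The question of \cite{FLSS} on faithful representations in $\PGL_2$ over global function fields is also not addressed here.
\end{rema}

\end{document}
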